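\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\G}{\mathsf G}
\newcommand{\Bs}{\mathsf B}
\newcommand{\av}[1]{\langle h\rangle_{#1}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[Macroscopic cycles for symmetrised random walks]{Macroscopic cycles and Poisson--Dirichlet statistics for symmetrised random walks on the lattice}
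\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One random walk with time horizon $[0,\beta]$ starts from every site of a box in $\Z^d$, and the walks are required to end in a permutation of their starting points. With Gaussian weights this is the lattice permutation model of Feynman and Kikuchi for the $\lambda$-transition of helium. We prove that for $d\ge3$ and large fixed $\beta$ the permutation has macroscopic cycles in the thermodynamic limit. These cycles contain a fraction of the sites which tends to one as $\beta\to\infty$, and their relative lengths follow the Poisson--Dirichlet law with parameter one. The same holds for every sufficiently dense and evenly spread set of starting points. The proof uses neither reflection positivity nor translation invariance. It rests on an exact harmonicity property of the cycles through a given set.
\end{abstract}

\maketitle

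\section{Introduction}

Let $\Lambda=\{0,\dots,L-1\}^d$ be a box with $N=L^d$ sites, and let $[0,\beta]$ be a time horizon. Take the law of the continuous-time simple random walk on $\Z^d$ started at $x$, and restrict it to the paths which are at $y$ at time $\beta$. Call this measure $\mu^\beta_{x,y}$ and its total mass $p_\beta(x,y)$. We start one walk from every site of $\Lambda$ and consider the symmetrised distribution
\begin{equation}\label{sym}
\P^{\rm(sym)}_{\Lambda,\beta}=\frac1{Z_{\Lambda,\beta}}\sum_{\sigma\in\mathfrak S_\Lambda}\ \bigotimes_{x\in\Lambda}\mu^\beta_{x,\sigma x},
\end{equation}
where $\mathfrak S_\Lambda$ is the set of permutations of $\Lambda$. It can be sampled in two stages. A permutation is drawn with probability
\begin{equation}\label{perm}
\P(\sigma)=\frac1{Z_{\Lambda,\beta}}\prod_{x\in\Lambda}p_\beta(x,\sigma x),
\end{equation}
and then each $x$ is joined to $\sigma x$ by an independent bridge. The bridges concatenate to loops, one for each cycle of $\sigma$. We ask how long the cycles are when $\beta$ is fixed and $L\to\infty$.

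One motivation comes from the work of Adams and Dorlas \cite{AD08}, in which the starting points are summed over as well. For $N\to\infty$ walks in a fixed box they obtain the Donsker--Varadhan rate function at finite $\beta$. They explain this heuristically by long cycles, and they name interacting systems as the next goal. The measure \eqref{sym} is of their type, conditioned on every site being the starting point of exactly one walk. This constraint is a hard-core interaction at full packing, and it destroys the product structure over cycles which makes the ideal Bose gas solvable.

The second motivation is older. Feynman \cite{F53} proposed that the $\lambda$-transition of helium is the onset of long cycles. He argued that the atoms of the liquid are evenly spread and may be frozen, which led him and Kikuchi \cite{K54} to \eqref{perm} with a Gaussian kernel on a lattice. Gandolfo, Ruiz and Ueltschi \cite{GRU07} showed that this model has no infinite cycles for small $\beta$, and found them numerically for large $\beta$ in $d=3$. Grosskinsky, Lovisolo and Ueltschi \cite{GLU12} conjectured, on heuristic and numerical grounds, that the long cycles are macroscopic and have Poisson--Dirichlet lengths. To our knowledge, even the existence of infinite cycles has remained open in every dimension.

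We prove the occurrence of infinite and of macroscopic cycles, and the Poisson--Dirichlet law, for all $d\ge3$ and all large $\beta$. The proof has three parts. First, we write $\sigma$ as a uniform pairing of incoming and outgoing edges in a random directed multigraph. Conditionally on the union of the cycles through a given set, the probabilities of arriving at its different points are then exactly harmonic. Hence a well connected set is exponentially unlikely to be missed by these cycles. Second, a multi-scale argument turns this bound into the statement that the cycles through one large fixed box fill most of the system. Third, shuffling the points of a randomly placed box changes the law of $\sigma$ by $o(1)$ in total variation. This gives the Poisson--Dirichlet law.

We now comment on earlier work. When the positions are integrated out freely, the cycle structure is well understood; see \cite{S93,BU09,BU11,EP19} and the recent paper \cite{S26}. For frozen positions, the rigorous results for \eqref{perm} that we know of concern small $\beta$, dimension one, or the construction of Gibbs measures \cite{B14,AFGL15,BR15}. The closest results on long cycles are those of Taggi \cite{T22} and of Quitmann and Taggi \cite{QT23a,QT23b}. They treat reflection positive models with nearest-neighbour steps on even tori, among them the double dimer model. They do not cover \eqref{perm} and do not give the law of the lengths. For the interchange process, Schramm \cite{S05} proved the Poisson--Dirichlet law on the complete graph, and Elboim and Sly \cite{ES22} proved the existence of infinite cycles in $d\ge5$. For the interacting Bose gas, K\"onig \cite{K26} gives a variational description with loops and interlacements, and \cite{O26a} proves condensation of dilute hard spheres. None of these results is used here.

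Some ideas are borrowed. The plan of exposing the cycles through pinned points and controlling sparse sets by a return probability is modelled on our understanding of the approach to the Heisenberg ferromagnet in \cite{O26b}. Lemma~\ref{harm} is a relative of the BEST theorem on Euler tours \cite{AB51}, although its proof needs no determinants. The union bound over embedded binary trees goes back to Sznitman \cite{Sz10} and R\'ath \cite{R15}.

Section~\ref{results} contains the results: the lattice model in Subsection~\ref{lattice}, general starting points in Subsection~\ref{general}, and preliminaries in Subsection~\ref{prelim}. The proofs are in Section~\ref{proofs}. A deterministic lemma on boxes is proved in the appendix, Section~\ref{appendix}.

\section{The Results}\label{results}

\subsection{Long cycles on the lattice}\label{lattice}
In \eqref{perm} we allow $p_\beta$ to be either the random walk kernel or Feynman's kernel $\exp(-\|x-y\|_2^2/4\beta)$. We also allow periodic boundary conditions, which means that $p_\beta(x,y)$ is replaced by $\sum_{k\in\Z^d}p_\beta(x,y+kL)$.

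Let $\lambda(\sigma)=(\lambda_1,\lambda_2,\dots)$ be the cycle lengths of $\sigma$ divided by $N$, in decreasing order and followed by zeros. The space of nonnegative decreasing sequences with sum at most one is compact for the norm $\|\cdot\|_2$, and this norm induces coordinatewise convergence. The Poisson--Dirichlet law $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of $U_1,(1-U_1)U_2,(1-U_1)(1-U_2)U_3,\dots$, where the $U_i$ are independent and uniform on $[0,1]$.

\begin{theorem}[{\bf Macroscopic cycles and their law}]\label{main}
Let $d\ge3$ and $\eps\in(0,1)$. There is $\beta_0=\beta_0(d,\eps)$ such that the following holds for all $\beta\ge\beta_0$, for both kernels and both boundary conditions. As $L\to\infty$, every limit point of the law of $\lambda(\sigma)$ is the law of
$$(\nu V_1,\nu V_2,\dots),$$
where $V$ has law $\mathrm{PD}(1)$, and $\nu$ takes values in $[1-\eps,1]$ and is independent of $V$.
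\end{theorem}

The proof is in Subsection~\ref{pfmain}. Write $C_x$ for the cycle containing $x$.

\begin{cor}\label{coro}
In the setting of Theorem~\ref{main} the following hold.
\begin{enumerate}
\item[(i)] For every $a>0$, $\ \liminf_{L\to\infty}N^{-1}\sum_{x}\P(|C_x|>aN)\ge1-\eps-a$.
\item[(ii)] The ratios $(\lambda_i/\lambda_1)_{i\ge1}$ converge in law to $(V_i/V_1)_{i\ge1}$ as $L\to\infty$.
\item[(iii)] With periodic boundary conditions, every local limit point of $\sigma$ is a translation invariant random permutation of $\Z^d$ in which the origin lies on an infinite cycle with probability at least $1-\eps$.
\end{enumerate}
\end{cor}

Together with the small-$\beta$ result of \cite{GRU07}, this shows that Feynman's model has a phase transition in every dimension $d\ge3$.

\begin{remark}
The conjecture in \cite{GLU12} goes further. It concerns all $\beta$ above the critical value, and it predicts that $\nu$ is deterministic and that cycles of diverging but submacroscopic length carry no mass. We do not prove these refinements. We only show that the mass outside the macroscopic cycles is at most $\eps$.
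\end{remark}

\subsection{General starting points}\label{general}
The lattice plays no role in the proof. We now take the typical jump length as the unit of length. Let $X\subset[0,L)^d$ be a set of $N$ points, and let $|x-y|$ be the sup-norm distance, either in the cube or in the torus. Fix $\Gamma\ge1$ and a nonincreasing function $\varphi\colon[0,\infty)\to(0,1]$. We assume:
\begin{enumerate}
\item[(A1)] Every half-open unit cube in $[0,L)^d$ contains at least $\rho$ and at most $\Gamma\rho$ points of $X$.
\item[(A2)] The matrix $(p(x,y))_{x,y\in X}$ is symmetric and positive semidefinite, and
$$\varphi(|x-y|)\le p(x,y)\le \e^{-|x-y|}.$$
\end{enumerate}
Let $\sigma$ be a random permutation of $X$ with $\P(\sigma)$ proportional to $\prod_xp(x,\sigma x)$.

\begin{theorem}[{\bf Dense configurations}]\label{gen}
Let $d\ge3$ and $\eps\in(0,1)$. There is $\rho_0=\rho_0(d,\Gamma,\varphi,\eps)$ such that for every $\rho\ge\rho_0$ the conclusion of Theorem~\ref{main} holds along every sequence $(L,X,p)$ with $L\to\infty$ that satisfies {\rm(A1)} and {\rm(A2)}.
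\end{theorem}

The proof is in Subsection~\ref{pfgen}. The hypothesis is Feynman's criterion that a cube of the size of the thermal wavelength contains many atoms.

\subsection{Preliminaries}\label{prelim}
We use three classical facts. Let $p$ be a positive semidefinite real matrix indexed by $X$. Write $p[A,B]$ for its submatrices and put $p[A]=p[A,A]$. For $|A|=|B|$ we have
\begin{equation}\label{perineq}
(\per p[A,B])^2\le\per p[A]\,\per p[B],\qquad \per p\ge\per p[A]\,\per p[X\setminus A].
\end{equation}
The first inequality is due to Marcus and Newman \cite{MN62}, the second to Lieb \cite{L66}. The third fact is the \emph{paintbox representation} \cite[Chapters 2 and 3]{P06}. Let $V$ have law $\mathrm{PD}(1)$, and put each element of a finite set $Q$ independently into class $i$ with probability $V_i$. Then the resulting partition has the law of the cycle partition of a uniform permutation of $Q$.

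Let $M$ be the power of two with $1\le L/M<2$. We divide $[0,L)^d$ into $M^d$ congruent \emph{cells}. Each contains between $\rho$ and $2^d\Gamma\rho$ points. Let $\Zc$ be the set of cells, identified with their centres, and let $z(x)$ be the cell of $x$.

Let $\ell$ be a large power of two. For large $L$ we can write $M=\ell_1\cdots\ell_J$ with powers of two $\ell_j\in[\ell2^j,\ell2^{j+2}]$. Indeed, for fixed $J$ the possible values of $\log_2M$ fill an integer interval of length $2J$, and these intervals overlap for large $J$. Divide $\Zc$ into nested \emph{$n$-boxes} with $\ell_1\cdots\ell_n$ cells on a side, $0\le n\le J$. The $0$-boxes are the cells, and the only $J$-box is $\Zc$. An \emph{$n$-bond} is a pair of $n$-boxes with a common face; the wrap-around of the torus is ignored. We also regard a box as the set of points of $X$ in it. The side length of an $n$-box is at most $s_n=2\prod_{j\le n}\ell2^{j+2}$. For fixed $\ell$ and $\rho$,
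\begin{equation}\label{sizes}
\log s_n=O(n^2),\qquad\log N=O(J^2).
\end{equation}

\section{Proofs}\label{proofs}

In Subsections~\ref{reduction}--\ref{pfgen} we assume (A1) and (A2). The constants $C,c>0$ depend only on $d,\Gamma,\varphi$, and $C_\ell$ may also depend on $\ell$. We put $\delta=10^{-12}$. Further parameters are fixed in this order: $\gamma$ small depending on $\eps$, then $\ell$ large, then an integer $t$ large, then $\rho$ large. Finally, $L$ is large.

\subsection{Reduction to a uniform pairing}\label{reduction}
We begin with a bound on the jumps $x\to\sigma x$. Note that $\sigma^{-1}$ has the same law as $\sigma$.

\begin{lemma}\label{jumps}
If $A\subset X$ is a union of cells, then
$$\E\prod_{x\in A}\Big(\e^{|\sigma x-x|/4}\rho^{\mathbf 1\{\sigma x=x\}}\Big)\le\e^{C|A|}.$$
\end{lemma}

\begin{proof}
Let $f\colon A\to X$ be injective and put $B=f(A)$. By \eqref{perineq},
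$$\P(\sigma|_A=f)=\frac{\per p[X\setminus A,X\setminus B]}{\per p}\prod_{x\in A}p(x,fx)\le\frac{\prod_{x\in A}p(x,fx)}{\sqrt{\per p[A]\,\per p[B]}}.$$
Let $b_z$ be the number of points of $B$ in the cell $z$. Keeping only the permutations which preserve the cells gives $\per p[B]\ge\varphi(2)^{|A|}\prod_zb_z!$. We use $b_z!\ge u_z^{b_z}\e^{-u_z}$ with $u_z=\rho\,\e^{-\operatorname{dist}(z,A)}$. Since $\sum_zu_z\le C|A|$, we get
$$\per p[B]\ge\prod_{x\in A}c\rho\,\e^{-|fx-x|}.$$
The case $f=\mathrm{id}$ gives $\per p[A]\ge(c\rho)^{|A|}$. Therefore $\P(\sigma|_A=f)\le\prod_{x\in A}C\rho^{-1}\e^{-|fx-x|/2}$. Summing over all maps $f$ and using (A1) proves the claim.
\end{proof}

Taking $A=X$ we obtain
\begin{equation}\label{meanjump}
\E\sum_x|\sigma x-x|\le CN,\qquad\P\Big(\sum_x|\sigma x-x|>CN\Big)\le\e^{-N}.
\end{equation}

Put $\psi(s)=c\,\varphi(2s)\e^{-s}$. One of $|x-z|$ and $|y-z|$ is at least $|x-y|/2$, so for small $c$
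$$\sum_{z\in\Zc}\psi(|x-z|)\,\psi(|y-z|)\le p(x,y).$$
Given $\sigma$, we label the jumps independently. The jump $x\to y=\sigma x$ receives the label $z\in\Zc$ with probability
\begin{equation}\label{label}
\psi(|x-z|)\psi(|y-z|)/p(x,y)\ \ge\ \psi(|x-z|)\psi(|y-z|),
\end{equation}
and otherwise no label. We also \emph{mark} each point independently with probability $1/2$.

This defines a directed multigraph $\G$ whose \emph{edges are the points of $X$}. Its vertices are the cells, together with one private vertex for each unlabelled jump. The vertex of a labelled jump is its label. The head $x^+$ of the edge $x$ is the vertex of the jump out of $x$, and the tail $x^-$ is the vertex of the jump into $x$. The marks are regarded as part of $\G$. A \emph{pairing} of $\G$ is a permutation $\sigma$ of $X$ with $(\sigma x)^-=x^+$ for all $x$.

In the joint weight of $\sigma$ and the labels, a labelled jump $x\to y$ contributes the factor $\psi(|x-x^+|)\psi(|y-y^-|)$. The product of these factors depends only on $\G$, and $\G$ also determines the unlabelled jumps. Hence
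\begin{equation}\label{uniform}
\text{given $\G$, the permutation $\sigma$ is a uniform pairing of $\G$.}
\end{equation}

Call $x$ \emph{anchored} if $x^+=z(x)$. Let $K$ be a large constant, fixed in the next proof, and put
$$\eta=\tfrac12\psi(K+3)^4,\qquad m=\lceil\eta\rho/8\rceil.$$
For an ordered pair $(z,z')$ of neighbouring cells, consider the marked points $x$ in the cell $z'$ with $x^-=z$ and $x^+=z'$. If there are at least $m$ of them, the first $m$ in some fixed order form the \emph{bundle} $\Bs(z,z')$. Otherwise the bundle is empty. A $0$-bond is \emph{weak} if one of its two bundles is empty. Let $\Bs$ be the union of all bundles, and let $b$ be $m$ times the number of ordered neighbouring pairs. Then $|\Bs|\le b$ and $b\ge cN$. All points of $\Bs$ are anchored, and each cell contains at most $2b/M^d$ of them.

\begin{lemma}\label{weak}
Any $k$ pairwise disjoint $0$-bonds are all weak with probability at most $\e^{-c\rho k}$.
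\end{lemma}

\begin{proof}
Fix one of the $2^k$ choices of an orientation $(z,z')$ for each bond, and let $A$ be the union of the $k$ cells $z'$. Call $x$ regular if $\sigma x\ne x$ and $|\sigma^{\pm1}x-x|\le K$. If $K$ is large and $\rho\ge\e^{K/4}$, Lemma~\ref{jumps} and Markov's inequality show that, except with probability $2\e^{-\rho k}$, at most $\rho k/4$ points of $A$ are not regular.

In that case we can choose at least $\rho k/4$ regular points of $A$, no two of them consecutive on a cycle, since every cycle can be properly coloured with three colours. Given $\sigma$, these points qualify independently for the bundles of their cells, each with probability at least $\eta$ by \eqref{label}. If all $k$ bundles are empty, fewer than $\eta\rho k/8$ of the points qualify. By Chernoff's bound this has probability at most $\e^{-\eta\rho k/32}$. For large $\rho$ the factor $2^k$ is absorbed.
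\end{proof}

\subsection{A Dirichlet form estimate for uniform pairings}
In this subsection $\G$ is any finite directed multigraph with edge set $X$ and with equal in- and out-degree at each vertex, and $\sigma$ is a uniform pairing of $\G$.

For $R\subset X$, let $[R]$ be the union of the cycles which meet $R$. The elements of $R$, called \emph{roots}, cut $[R]$ into trails. The \emph{trail} of $x\in R$ is $(x,\sigma x,\dots,\sigma^{j-1}x)$, where $j\ge1$ is minimal with $\sigma^jx\in R$. Its \emph{destination} is $\sigma^jx$. For $S\subset F\subset X$ and a function $h$ on the vertices, put
$$\Dc_{F,S}(h)=\sum_{x\in F\setminus S}\big(h(x^+)-h(x^-)\big)^2+\sum_{x\in S}\big(h(x^+)^2+h(x^-)^2\big).$$
This is the Dirichlet form of the network $F$, grounded at the midpoints of the edges in $S$.

\begin{lemma}[{\bf Harmonicity}]\label{harm}
Let $R=S\cup T$ with $S\cap T=\emptyset$. Condition on the set $[R]$ and on the trails and destinations of some of the roots in $T$. Assume that these destinations all lie in $T$. Let $F'$ be the union of the other trails. Then there is a function $h$ from the vertices to $[0,1]$, determined by the conditioning, such that
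\begin{enumerate}
\item[(a)] for $x\in F'$, the conditional probability that the trail containing $x$ has its destination in $T$ equals $h(x^+)$;
\item[(b)] $\Dc_{F'\setminus T,S}(h)\le|T|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,x'\in F'$ have the same head. If they lie on the same trail, they have the same destination. If not, exchange $\sigma x$ and $\sigma x'$. This exchanges the remaining parts of two trails and closes no cycle without a root. It is therefore an involution which preserves the conditioning and exchanges the destinations of $x$ and $x'$. So the probability in (a) depends only on $x^+$. This defines $h$ on the heads of $F'$, and we put $h=0$ elsewhere.

The set $F''=\sigma(F')$ is determined by the conditioning. It contains $S$, and $F''\setminus R=F'\setminus R$. For $y\in F''$ put $g(y)=h(y^+)$ if $y\notin R$, and $g(y)=\mathbf 1_T(y)$ if $y\in R$. Then $g(y)$ is the conditional probability that the trail containing $\sigma^{-1}y$ has its destination in $T$. At each vertex $v$, the permutation $\sigma$ maps the edges of $F'$ with head $v$ bijectively to the edges of $F''$ with tail $v$. Counting in two ways the passages through $v$ with destination in $T$, we get
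$$\sum_{y\in F'':\,y^-=v}\big(g(y)-h(v)\big)=0.$$
Multiplying by $h(v)$ and summing over $v$ gives
$$\sum_{y\in F''}g(y)h(y^-)=\sum_{y\in F''}h(y^-)^2=\sum_{x\in F'}h(x^+)^2.$$
Consequently
$$\sum_{y\in F''}\big(g(y)-h(y^-)\big)^2=\sum_{y\in F''}g(y)^2-\sum_{x\in F'}h(x^+)^2=|F''\cap T|-\sum_{x\in F'\cap R}h(x^+)^2 .$$
This implies (b).
\end{proof}

\begin{prop}[{\bf Well connected sets are not missed}]\label{key}
Let $S,T\subset X$, $|T|=k\ge1$ and $\theta>0$. Let $\Ac$ be the event that $T\cap[S]=\emptyset$ and
\begin{equation}\label{wellconn}
\sum_{x\in T}h(x^+)\le\theta\sqrt{k\,\Dc_{[S],S}(h)}\qquad\text{for all }h\ge0.
\end{equation}
Then $\P(\Ac)\le(\e\theta)^k$.
\end{prop}

\begin{proof}
We may assume $S\cap T=\emptyset$. Reveal $[S\cup T]$, and then reveal the trails of the roots in $T$ one at a time, as follows. Suppose that $i<k$ trails have been revealed, all with destination in $T$, and let $h$ be given by Lemma~\ref{harm}. If $\sum_{x\in T}h(x^+)>\theta k$, we stop. Otherwise some root $x\in T$ with unrevealed trail has $h(x^+)\le\theta k/(k-i)$. We reveal its trail, and we stop if its destination is not in $T$. The probability of never stopping is at most $\theta^kk^k/k!\le(\e\theta)^k$.

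On $\Ac$, every trail from $T$ is disjoint from $[S]$ and has its destination in $T$. So at each stage $[S]\subset F'\setminus T$, and $\Dc_{[S],S}(h)\le k$ by Lemma~\ref{harm}(b). By \eqref{wellconn} we never stop.
\end{proof}

\subsection{The cycles through a box}
We return to the random multigraph $\G$. Fix $F\subset X$. All notions in this paragraph refer to $F$. A $0$-bond is \emph{open} if one of its two bundles has at least $m/2$ edges in $F$, and \emph{closed} otherwise. For $n\ge1$, an $n$-bond is \emph{open} if all closed $(n-1)$-bonds inside the union of its two boxes have one $(n-1)$-box in common, and \emph{closed} otherwise. An $n$-box is \emph{good} if the same holds for the closed $(n-1)$-bonds inside it. Every cell is good. A sub-box of a good $n$-box $B$, that is, an $(n-1)$-box in $B$, is \emph{live} if it belongs to an open $(n-1)$-bond inside $B$. The box $\Zc$ is \emph{connected} if it is good, and the live sub-boxes of a connected box are \emph{connected}. Put
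$$\Ec(h)=\sum_{\text{open $0$-bonds }\{z,z'\}}\big(h(z)-h(z')\big)^2,\qquad u(F)=1-\frac{|\Bs\cap F|}{b}.$$
We call $F$ \emph{tame} if $\Zc$ is good and $u(F)\le\delta$. Every superset of a tame set is tame.

The following deterministic lemma is proved in the appendix. It is the only place where $d\ge3$ is essential.

\begin{lemma}\label{boxes}
Let $\ell\ge\ell_0(d)$. For every $n$-bond there is a family $\Wc$, not depending on $F$, of at most $\exp(C_\ell2^n)$ sets, each consisting of $2^n$ pairwise disjoint oriented $0$-bonds. If the $n$-bond is closed, then some $W\in\Wc$ consists of closed bonds.

If $\Zc$ is good, there is a linear functional $h\mapsto\bar h$ such that the following hold for all $h\colon\Zc\to\R$.
\begin{enumerate}
\item[(i)] At most $\ell^{-d}M^d$ cells are not connected. Every connected box contains a connected cell. If an $n$-box is not connected, then for some $j\in[n,J-1]$ the $j$-box containing it forms a closed $j$-bond with a connected box. Every $(J-1)$-bond contains a connected box.
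\item[(ii)] If $z_1,\dots,z_k$ are connected cells in distinct $(J-1)$-boxes and $k\le16^J$, then $\sum_i|h(z_i)-\bar h|\le C_\ell\sqrt{k\Ec(h)}$. Moreover,
$$\sum_{z\ \mathrm{connected}}|h(z)-\bar h|\le C_\ell2^{-J}M^d\sqrt{\Ec(h)}.$$
\item[(iii)] Let $B$ be a connected $n$-box, $n\ge1$, and let $B^\circ$ be the set of cells which belong to an open $0$-bond inside $B$. Then
$$|\bar h|\le4^{-n}\Big(C_\ell\sqrt{\Ec(h)}+\big(\textstyle\sum_{z\in B^\circ}h(z)^2\big)^{1/2}\Big).$$
\item[(iv)] If an $n$-bond is closed and one of its boxes is connected, then some $W\in\Wc$, not depending on $h$, consists of closed bonds and satisfies
\begin{equation}\label{witness}
\sum_{(z,z')\in W}h(z')\le2^n\bar h+C_\ell\sqrt{2^n\Ec(h)}.
\end{equation}
\end{enumerate}
\end{lemma}

Let $S\subset F$ and $\Dc=\Dc_{F,S}(h)$. Each open $0$-bond carries at least $m/4$ edges of $F$, even after any two edges have been deleted or given other endpoints. So, also after such a change,
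\begin{equation}\label{ED}
\Ec(h)\le8\Dc/m .
\end{equation}
If $S$ contains a connected $n$-box $B$ with $n\ge1$, then each cell of $B^\circ$ is an endpoint of at least $m/4$ edges in $S$. Hence Lemma~\ref{boxes}(iii) gives
\begin{equation}\label{ground}
|\bar h|\le C_\ell4^{-n}\sqrt{\Dc/m}.
\end{equation}

We shall need to remove a cycle one point at a time. For deterministic $S\subset X$ and $x,y\in X$, let $F(S,x,y)$ be the union of the cycles of $(x\,y)\circ\sigma$ which meet $S$. We call it a \emph{test set with roots $S$}. For $x=y$ it equals $[S]$. By \eqref{uniform}, given $\G$, the permutation $(x\,y)\circ\sigma$ is a uniform pairing of the multigraph obtained by exchanging the tails of $x$ and $y$. So Proposition~\ref{key} applies to test sets, with $\Dc$ computed in this multigraph, and \eqref{ED} and \eqref{ground} remain valid.

We choose $\ell$ so large that $2\ell^{-d}\le\delta$ and $2^d\Gamma\ell^{-d}\le\gamma/2$. For tame $F$, the cells which are not connected then contain at most $\delta b$ points of $\Bs$ and at most $\gamma N/2$ points of $X$.

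\begin{lemma}\label{front}
For every test set $F$ and every $n$-bond, $0\le n<J$,
$$\P(F\text{ is tame, the bond is closed, and one of its boxes is connected})\le\e^{-2^n}.$$
Consequently, for every $n$-box $B$,
\begin{equation}\label{notconn}
\P(F\text{ is tame and $B$ is not connected})\le C\e^{-2^n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the roots of $F$ and put $k=2^n$. For $W\in\Wc$, let $\Ac_W$ be the event that $F$ is tame, all bonds of $W$ are closed, and \eqref{witness} holds for all $h$. By Lemma~\ref{weak}, the probability that at least half of the bonds of $W$ are weak is at most $2^k\e^{-c\rho k/2}$. We condition on a multigraph $\G$ for which this does not happen.

Independently of $\sigma$, we draw two random sets. The set $T$ contains $t$ distinct uniformly chosen edges from $\Bs(z,z')$ for each $(z,z')\in W$ which is not weak. Thus $tk/2\le|T|\le tk$. The set $T'$ consists of $tk/\delta$ independent uniform draws from $\Bs$. We call the draw successful if $T\cap F=\emptyset$, and if the draws in $T'$ lie in $F$, in connected cells, and in distinct $(J-1)$-boxes.

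Suppose that $\Ac_W$ occurs. More than half of each bundle used for $T$ lies outside $F$. So $T\cap F=\emptyset$ has probability at least $3^{-|T|}$, provided $m\ge6t$. There are $\ell_J^d\ge8^J$ boxes of level $J-1$, and $k\le2^J$. So for large $L$ the boxes already hit by $T'$ contain at most $\delta b$ points of $\Bs$, and each draw for $T'$ succeeds with probability at least $1-3\delta$. The draw is therefore successful with probability at least
$$3^{-|T|}(1-3\delta)^{tk/\delta}\ge(3\e^8)^{-|T|}.$$

After a successful draw we have $T'\subset F$. Hence $F$ is also the union of the cycles which meet $S\cup T'$, and we may ground the network at $T'$ as well. Let $h\ge0$ and $\Dc=\Dc_{F,S\cup T'}(h)$. By Lemma~\ref{boxes}(ii) and \eqref{ED}, for large $\rho$,
$$|T'|\,\bar h\le\sum_{x\in T'}h(x^+)+C_\ell\sqrt{|T'|\Ec(h)}\le2\sqrt{|T'|\Dc}.$$
Together with \eqref{witness} this gives, again for large $\rho$,
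$$\sum_{x\in T}h(x^+)\le tk\bar h+C_\ell t\sqrt{k\Ec(h)}\le\big(2\sqrt\delta+C_\ell\sqrt{t/m}\big)\sqrt{tk\Dc}\le5\sqrt\delta\,\sqrt{|T|\Dc}.$$
We apply Proposition~\ref{key} to $S\cup T'$ and $T$, conditionally on the draw, and obtain
$$\P(\Ac_W\mid\G)\le\big(3\e^8\cdot5\e\sqrt\delta\big)^{|T|}\le\e^{-2|T|}\le\e^{-tk}.$$
By Lemma~\ref{boxes}(iv), the probability to be estimated is at most $\e^{C_\ell k}(2^k\e^{-c\rho k/2}+\e^{-tk})$. This is at most $\e^{-k}$ when $t$, and then $\rho$, are large. The bound \eqref{notconn} follows from Lemma~\ref{boxes}(i) by summing over $j\ge n$.
\end{proof}

Let $a(F)$ be the number of anchored points outside $F$.

\begin{lemma}\label{dense}
If the roots $S$ of a test set $F$ contain an $n$-box $B$, $1\le n\le J$, then
$$\P\big(F\text{ is tame and }a(F)\ge\gamma N\big)\le C\e^{-2^n}.$$
\end{lemma}

\begin{proof}
By \eqref{notconn} we may add the condition that $B$ is connected. On the resulting event, at least $\gamma N/2$ anchored points outside $F$ lie in connected cells. Let $T$ consist of $k=2^n$ independent uniform draws from $X$. For large $L$, with probability at least $(\gamma/4)^k$, all draws are such points and lie in distinct $(J-1)$-boxes. In that case Lemma~\ref{boxes}(ii), \eqref{ED} and \eqref{ground} give
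$$\sum_{x\in T}h(x^+)\le k\bar h+C_\ell\sqrt{k\Ec(h)}\le C_\ell m^{-1/2}\sqrt{k\,\Dc_{F,S}(h)}.$$
By Proposition~\ref{key}, the event has probability at most $(4\e C_\ell/(\gamma\sqrt m))^k$. This is at most $\e^{-k}$ for large $\rho$.
\end{proof}

Both lemmas assume tameness. We now remove this assumption by a continuity argument. Since $b\ge cN$, we may require that $\gamma N\le\delta b/4$.

\begin{prop}\label{tame}
With the maximum taken over all $n$-boxes $Q$,
$$\lim_{n\to\infty}\limsup_{L\to\infty}\max_Q\P([Q]\text{ is not tame})=0.$$
\end{prop}

\begin{proof}
Let $Q=Q_n\subset\dots\subset Q_J=X$ be the boxes containing $Q$. Enumerate $X$ as $x_1,\dots,x_N$ so that each $Q_j$ is an initial segment, and put $S_i=\{x_1,\dots,x_i\}$. We consider the test sets $F_{i,y}=F(S_i,x_i,y)$ for $|Q|\le i\le N$ and $y\in X$.

If $x_i\in[S_{i-1}]$, then $[S_i]=[S_{i-1}]$. Otherwise, for $y=\sigma^kx_i$ with $0<k<|C_{x_i}|$,
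$$F_{i,y}=[S_{i-1}]\cup\{x_i,\sigma x_i,\dots,\sigma^{k-1}x_i\}.$$
Hence there is a decreasing chain of sets $F_{i,y}$ from $X$ to $[Q]$ which loses one point at each step.

\step{Step 1: The start of the chain.} With probability tending to one, $u(X)\le\delta/4$ and all $(J-1)$-bonds are open for $X$. Indeed, if $u(X)>\delta/4$, there are $c\delta M^d$ disjoint weak bonds. By Lemma~\ref{weak} this has probability at most $2^{dM^d}\e^{-c\rho\delta M^d}$. Next, every $0$-bond which is closed for $X$ is weak. By Lemmas~\ref{weak} and~\ref{boxes}, some $(J-1)$-bond is closed with probability at most $dM^d\exp((C_\ell-c\rho)2^{J-1})$. Both bounds tend to zero, the second by \eqref{sizes}.

\step{Step 2: The box $\Zc$ stays good.} By Lemma~\ref{front} and Lemma~\ref{boxes}(i), except with probability $dM^dN^2\exp(-2^{J-1})\to0$, all $(J-1)$-bonds are open for every tame set $F_{i,y}$. Removing one point can only close $(J-1)$-bonds which contain the $(J-1)$-box of that point. So $\Zc$ is good for the successor of any tame set in the chain. By induction, the chain consists of tame sets for as long as $u\le\delta$.

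\step{Step 3: The deficit $u$ stays small.} Suppose that the events of Steps 1 and 2 occur and that $[Q]$ is not tame. Along the chain, $u$ increases in steps of at most $1/b$ from at most $\delta/4$ to more than $\delta$. So the chain contains at least $\delta b/2-1\ge\gamma N$ tame sets $F$ with $u(F)\ge\delta/2$. Each of them has $a(F)\ge|\Bs\setminus F|\ge\delta b/4\ge\gamma N$. By Lemma~\ref{dense}, the expected number of pairs $(i,y)$ for which $F_{i,y}$ is tame and $a(F_{i,y})\ge\gamma N$ is at most $CN\sum_{j=n}^{J-1}|Q_{j+1}|\e^{-2^j}$. Markov's inequality now gives
$$\limsup_{L\to\infty}\max_Q\P([Q]\text{ is not tame})\le\frac{C\rho}{\gamma}\sum_{j\ge n}s_{j+1}^d\,\e^{-2^j}.$$
By \eqref{sizes} this tends to zero as $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{gen}}\label{pfgen}
In this subsection $o(1)$ denotes a quantity which tends to zero when first $L\to\infty$ and then $n\to\infty$, uniformly in the $n$-box $Q$ and in the point $y$ below.

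\step{Step 1: The cycles through $Q$ contain most points.} We show that
\begin{equation}\label{mass}
\P\big(|[Q]|<(1-\eps)N\big)=o(1).
\end{equation}
By \eqref{meanjump}, with probability tending to one, at most $\eps N/2$ jumps are longer than $K_1=2C/\eps$. If moreover $|[Q]|<(1-\eps)N$, then at least $\eps N/2$ points outside $[Q]$ have a jump of length at most $K_1$. Given $\sigma$, these points are anchored independently, each with probability at least $\psi(K_1+1)^2$. We require that $\gamma\le\eps\psi(K_1+1)^2/4$, which is the last condition on $\gamma$. Then $a([Q])\ge\gamma N$ with conditional probability tending to one. By Lemma~\ref{dense} and Proposition~\ref{tame}, the event $a([Q])\ge\gamma N$ has probability $o(1)$. This proves \eqref{mass}.

\step{Step 2: No macroscopic piece of a cycle avoids $Q$.} For $y\in X\setminus Q$, let $P_y$ be the set of points $x$ for which the sequence $\sigma x,\sigma^2x,\dots$ reaches $y$ before it reaches $Q$. We show that
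\begin{equation}\label{short}
\E|P_y|=o(1)\,N.
\end{equation}
All notions now refer to $F=[Q\cup\{y\}]$, which contains $P_y$. Let $\Omega$ be the event that $F$ is tame and $Q$ is connected. It is determined by $\G$ and $F$. By Proposition~\ref{tame} and \eqref{notconn}, $\P(\Omega^{\rm c})=o(1)$.

Apply Lemma~\ref{harm} with $S=Q$ and $T=\{y\}$, without revealing any trail. It gives $\P(x\in P_y\mid\G,F)=h(x^+)$ for $x\in F$, where $\Dc_{F\setminus\{y\},Q}(h)\le1$. On $\Omega$, Lemma~\ref{boxes}(ii), \eqref{ED} and \eqref{ground} yield
$$\sum_{z\ \mathrm{connected}}h(z)\le C_\ell2^{-n}M^d.$$
Fix $j$, and let $Y$ be the number of $x\in P_y$ whose head is a connected cell in the $j$-box of $x$. A $j$-box contains at most $C\rho s_j^d$ points, so
$$\E[Y;\Omega]\le C_\ell s_j^d2^{-n}N.$$

We now remove the condition on the head. Call $x$ \emph{free} if neither $x$ nor $\sigma x$ is marked. Given $\sigma$, this has probability at least $1/4$. Let $Y'$ be the number of free points $x\in P_y$ with $|\sigma x-x|\le s_j$ whose $j$-box is connected. The labels of the jumps out of free points do not affect the bundles. So $\Omega$, the connected boxes and the points counted by $Y'$ are determined by $\sigma$, the marks and the other labels. Given these data, each point counted by $Y'$ is counted by $Y$ with probability at least $\psi(2s_j)^2$, by \eqref{label} and Lemma~\ref{boxes}(i). Hence $\E[Y';\Omega]\le\psi(2s_j)^{-2}\,\E[Y;\Omega]$. Using \eqref{meanjump} for the long jumps and \eqref{notconn} for the $j$-boxes which are not connected, we obtain
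$$\frac{\E|P_y|}{4N}\le\frac{C_\ell s_j^d}{\psi(2s_j)^2}\,2^{-n}+\P(\Omega^{\rm c})+\frac C{s_j}+C\e^{-2^j}.$$
Letting $L\to\infty$, then $n\to\infty$, and then $j\to\infty$ proves \eqref{short}.

\step{Step 3: Shuffling a random box.} Fix $n$. Let $\mathbf Q$ be a uniformly chosen $n$-box and $\tau$ a uniform permutation of $\mathbf Q$, both independent of $\sigma$. We show that the total variation distance between the laws of $\tau\circ\sigma$ and $\sigma$ tends to zero as $L\to\infty$.

Let $q$ be the number of $n$-boxes. For fixed $n$ it is of order $N$. Condition on the sets $\sigma^{-1}(Q)$ for all $n$-boxes $Q$. The bijections $\sigma\colon\sigma^{-1}(Q)\to Q$ are then independent. Let $f_Q$ be the density of the uniform law on these bijections with respect to their conditional law. The law of $\tau\circ\sigma$ has density $q^{-1}\sum_Qf_Q$ with respect to $\P$. The $f_Q$ are conditionally independent and have conditional mean one.

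If all points of $\sigma^{-1}(Q)$ are within distance $r$ of $Q$, then $f_Q\le\varphi(r+s_n)^{-|Q|}$ by (A2). By \eqref{meanjump}, the expected number of the other boxes is at most $CN/r$. A variance bound for the first kind of box gives
$$\E\Big|\frac1q\sum_Qf_Q-1\Big|\le\frac{\varphi(r+s_n)^{-C\rho s_n^d}}{\sqrt q}+\frac{2CN}{rq}.$$
We let $L\to\infty$ and then $r\to\infty$.

\step{Step 4: Conclusion.} Take $\mathbf Q$ as the set of roots, and let $w_x$ be the length of the trail of $x\in\mathbf Q$ under $\sigma$. Put $\nu'=|[\mathbf Q]|/N=\sum_xw_x/N$. The permutation $\tau\circ\sigma$ has the same trails as $\sigma$, and the same cycles outside $[\mathbf Q]$. Its destinations form a uniform permutation of $\mathbf Q$, conditionally on $\sigma$ and $\mathbf Q$. So the lengths of its cycles through $\mathbf Q$ are the sums of the $w_x$ over the cycles of this uniform permutation.

We realise these cycles by the paintbox, with $V$ independent of $(\sigma,\mathbf Q)$. Let $\Sigma_i$ be the sum of the $w_x$ in class $i$. Given $\sigma$, $\mathbf Q$ and $V$, it has mean $N\nu'V_i$ and variance at most $V_i\sum_xw_x^2$. Decreasing rearrangement is a contraction for $\|\cdot\|_2$. Therefore
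$$\E\big\|\lambda(\tau\circ\sigma)-\nu'V\big\|_2^2\le\frac1{N^2}\,\E\Big[\sum_{x\in\mathbf Q}w_x^2+\sum_{\text{cycles }C:\ C\cap\mathbf Q=\emptyset}|C|^2\Big].$$
Counting ordered pairs of points gives
$$\sum_{y\notin\mathbf Q}|P_y|=\sum_{x\in\mathbf Q}\binom{w_x}2+\sum_{\text{cycles }C:\ C\cap\mathbf Q=\emptyset}|C|^2.$$
So the previous bound is at most $N^{-2}(N+2\,\E\sum_y|P_y|)$, which is $o(1)$ by \eqref{short}.

By \eqref{mass} we may replace $\nu'$ by $\max\{\nu',1-\eps\}$, and by Step 3 we may replace the law of $\tau\circ\sigma$ by that of $\sigma$. The laws of $\nu V$, with $\nu\in[1-\eps,1]$ independent of $V$, form a compact set. We have shown that the bounded Lipschitz distance from the law of $\lambda(\sigma)$ to this set is $o(1)$. This distance does not depend on $n$, so it tends to zero as $L\to\infty$. \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{coro}}\label{pfmain}
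Let $\beta\ge1$ and $r=\lceil\sqrt\beta\,\rceil$, and normalise the Gaussian kernel by the factor $(4\pi\beta)^{-d/2}$. Both kernels satisfy, with $C=C(d)$,
$$r^dp_\beta(0,x)\le C\e^{-2|x|/r},\qquad\inf_{\beta\ge1}\ \inf_{|x|\le sr}r^dp_\beta(0,x)>0\quad\text{for every }s\ge0.$$
For the Gaussian kernel this is immediate. For the random walk, the first bound follows by shifting the contour of the Fourier integral by $2\mathrm i/r$ in one coordinate. The second follows from the local limit theorem for large $\beta$, and from positivity and continuity for bounded $\beta$. For $L\ge r$, the periodised kernels satisfy the same bounds with the torus distance and with $\e^{-|x|/r}$ in place of $\e^{-2|x|/r}$. All these kernels are positive semidefinite, since their Fourier transforms are nonnegative.

Take $X=r^{-1}\Lambda$ and multiply the kernel by a suitable constant, which does not change \eqref{perm}. Then (A1) holds with $\rho=r^d$ and $\Gamma=1$, and (A2) holds with a function $\varphi$ depending only on $d$. So Theorem~\ref{main} follows from Theorem~\ref{gen}.

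For Corollary~\ref{coro}(i), the average in question equals $\E\sum_i\lambda_i\mathbf 1\{\lambda_i>a\}$, and the sum is lower semicontinuous in $\lambda$. A size-biased pick from $V$ is uniform on $[0,1]$, so for $\lambda=\nu V$ the expectation equals $\E(\nu-a)_+\ge1-\eps-a$. Part (ii) holds because $\nu>0$ cancels in the ratios.

For (iii), translation invariance and \eqref{meanjump} show that the jumps of $\sigma$ and $\sigma^{-1}$ are tight. So local limit points exist and are permutations of $\Z^d$. The event $\{|C_0|\le k\}$ is open in the product topology. By (i) and translation invariance, its probability in the limit is at most $\eps+a$ for all $k$ and all $a>0$. \qed

\section{Appendix}\label{appendix}

\subsection{Proof of Lemma~\ref{boxes}}
For a box or bond $D$, let $\Ec_D$ be the part of $\Ec(h)$ which comes from the $0$-bonds inside $D$. The sub-boxes of $D$ form a rectangular grid. It stays connected when one vertex is removed, and any two neighbours of that vertex are joined by a path of length at most four avoiding it. The grid has no triangles, so a family of its bonds without a common vertex contains two disjoint bonds.

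It follows that in a good box all sub-boxes but at most one are live, and that the live ones are joined by open bonds inside the box. Both boxes of an open bond are good, so live sub-boxes are good.

\step{Step 1: Averages.} Put $\av z=h(z)$ for a cell $z$. For a good box $B$ of level $n\ge1$, let $\av B$ be the average of $\av{B_1}$ over its live sub-boxes $B_1$. We claim that for every open $n$-bond $D=B\cup B'$,
\begin{equation}\label{adj}
\big(\av B-\av{B'}\big)^2\le2^{-n(n+1)/2}\,\Ec_D.
\end{equation}
This is trivial for $n=0$. Let $n\ge1$, and put $g(B_1)=\av{B_1}$ for the sub-boxes which belong to an open bond inside $D$. This covers all sub-boxes, except possibly the common vertex of the closed bonds. If that vertex is not covered, give it the value of $g$ at one of its neighbours. Because of the detours of length at most four, the sum of the squared increments of $g$ over all bonds of the grid is at most $C$ times the sum over the open bonds.

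Each of $\av B$ and $\av{B'}$ is an average of $g$ over at least $\ell_n^d/2$ vertices. The Poincar\'e inequality on the grid has constant $C\ell_n^2$. With the induction hypothesis this gives
$$\big(\av B-\av{B'}\big)^2\le C\ell_n^{2-d}\,2^{-n(n-1)/2}\cdot2d\,\Ec_D.$$
Since $d\ge3$ and $\ell_n\ge\ell2^n$, the claim follows for large $\ell$.

Now let $B$ be a good $n$-box, $n\ge1$, and let $D$ be either $B$ or any $n$-bond containing $B$. Suppose that a sub-box $B_1$ of $D$ is joined to the live sub-boxes of $B$ by open bonds inside $D$. Summing \eqref{adj} along paths of length at most $2\ell_n^d$ gives
\begin{equation}\label{up}
\big|\av{B_1}-\av B\big|\le2\ell_n^d\,2^{-n(n-1)/4}\sqrt{\Ec_D}\le C_\ell4^{-n}\sqrt{\Ec_D}.
\end{equation}

\step{Step 2: Proof of (i)--(iii).} Put $\bar h=\av\Zc$. The fraction of cells which are not connected is at most $\sum_j\ell_j^{-d}\le\ell^{-d}$. If a box is not connected, consider the largest box containing it which is not connected. This is the only sub-box of a connected box which is not live. So it forms a closed bond with a live neighbour. The remaining assertions of (i) are immediate.

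If $B_1\subset B$ are connected boxes and $B_1$ has level $n$, then iterating \eqref{up} gives
\begin{equation}\label{tel}
\big|\av{B_1}-\av B\big|\le C_\ell4^{-n}\sqrt{\Ec_B}.
\end{equation}
Thus a connected cell $z$ in the $(J-1)$-box $B$ satisfies
$$|h(z)-\bar h|\le C_\ell\big(\sqrt{\Ec_B}+4^{-J}\sqrt{\Ec(h)}\big).$$
The sum of $\Ec_B$ over the $(J-1)$-boxes is at most $\Ec(h)$. Both bounds in (ii) now follow from the Cauchy--Schwarz inequality, the second because $\ell_J^{-d/2}\le2^{-J}$.

For (iii), $\av B$ is an average of $h$ over $B^\circ$ with weights at most $\prod_{j\le n}(\ell_j^d-1)^{-1}\le16^{-n}$. So $|\av B|\le4^{-n}(\sum_{z\in B^\circ}h(z)^2)^{1/2}$, and we apply \eqref{tel}.

\step{Step 3: The families $\Wc$ and proof of (iv).} For a $0$-bond, $\Wc$ consists of its two orientations. For an $n$-bond $D$ with $n\ge1$, it consists of all unions $W_1\cup W_2$, where $W_1$ and $W_2$ belong to the families of two disjoint $(n-1)$-bonds inside $D$. The maximal size $\kappa_n$ of such a family satisfies $\kappa_n\le(2d\ell_n^d\kappa_{n-1})^2$. Since $\sum_j2^{-j}\log\ell_j\le C_\ell$, we get $\log\kappa_n\le C_\ell2^n$. A closed $n$-bond contains two disjoint closed $(n-1)$-bonds. By induction, some member of its family consists of closed bonds.

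Now let $D=B\cup B'$ be a closed $n$-bond with $B$ good. We show by induction that some $W\in\Wc$ consists of closed bonds and satisfies, for all $h$,
\begin{equation}\label{ind}
\Big|\sum_{(z,z')\in W}h(z')-2^n\av B\Big|\le\alpha_n\sqrt{\Ec_D},
\end{equation}
where $\alpha_0=0$ and $\alpha_n=\sqrt2\,\alpha_{n-1}+C_\ell2^{-n}$. For $n=0$ we orient the bond towards $B$.

Let $n\ge1$, and let $\mathcal K$ be the set of sub-boxes of $D$ which are joined to the live sub-boxes of $B$ by open bonds inside $D$. All boxes in $\mathcal K$ are good. Suppose that all closed $(n-1)$-bonds inside $D$ with an end in $\mathcal K$ had a common vertex $B_*$. The grid without $B_*$ is connected and meets $\mathcal K$, and none of its closed bonds touches $\mathcal K$. So it is contained in $\mathcal K$. Then every closed bond inside $D$ has an end in $\mathcal K$ and hence contains $B_*$. This contradicts the assumption that $D$ is closed.

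So there are two disjoint closed $(n-1)$-bonds $D_1,D_2$ inside $D$ with ends $B_1,B_2\in\mathcal K$. Apply the induction hypothesis to $(D_i,B_i)$, and let $W$ be the union of the two resulting sets. We have $\sqrt{\Ec_{D_1}}+\sqrt{\Ec_{D_2}}\le\sqrt{2\Ec_D}$, and \eqref{up} compares $\av{B_i}$ with $\av B$. This proves \eqref{ind}.

Finally, $\alpha_n\le C_\ell2^{n/2}$. If $B$ is connected, then \eqref{tel} gives $2^n|\av B-\bar h|\le C_\ell\sqrt{\Ec(h)}$, and \eqref{witness} follows. \qed

\end{document}
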